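\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\EE{\mathcal{E}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\WW{\mathcal{W}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Regularization in isothermal gas dynamics]
{Regularization and global solvability\\
of the isothermal gas dynamics equations\\
with data of locally finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{AMS Subject Classification:} 35L65, 35B65, 76N10.
\newline
\textit{Key Words:} isothermal Euler equations, finite energy, vacuum, bounded variation, Glimm--Lax theory, front tracking.}

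\begin{abstract}
We construct global entropy solutions of the one-dimensional isothermal Euler equations for data of locally finite energy, under a condition at infinity which cannot be omitted. Density and velocity may be unbounded, and vacuum is allowed. This removes the pointwise bounds required by Huang and Wang and by LeFloch and Shelukhin. The conclusion is also stronger. For positive times, outside at most two half-lines, the solution contains no vacuum and has locally bounded variation. If the initial mass and energy are spread uniformly at some scale, the density is eventually bounded above and below uniformly in time, and the variation per unit length decays like $1/t$. Thus, for this system, the Glimm--Lax theorem holds without any smallness assumption. The proof rests on an interior estimate for the total variation which does not involve the initial data.
\end{abstract}
\maketitle

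\section{Introduction}

This paper deals with the one-dimensional flow of an isothermal gas. Once the sound speed is normalized, the density $\rho\ge0$ and the velocity $u$ obey
\begin{equation}\label{euler}
\del_t\rho+\del_x(\rho u)=0,\qquad \del_t(\rho u)+\del_x(\rho u^2+\rho)=0 .
\end{equation}

Two existence theories are available for large data. Nishida \cite{Nishida} assumed that $u_0$ and $\ln\rho_0$ have bounded variation. Huang and Wang \cite{HW} and, by another argument, LeFloch and Shelukhin \cite{LS} used compensated compactness to treat data which may reach the vacuum and satisfy
\begin{equation}\label{inv}
|u_0|+\ln\rho_0\le K .
\end{equation}
Theorem 2.1 of \cite{LS} is stated under the related hypothesis
\begin{equation}\label{LSdata}
0\le\rho_0\in L^\infty(\RR),\qquad |u_0|\le c_0(1+|\ln\rho_0|).
\end{equation}
Compensated compactness gives no bound on the variation of the solution and no description of its vacuum set. Both theories need pointwise bounds on the data. For the pressure $\rho^\gamma$ with $\gamma>1$ such bounds have been replaced by finiteness of the energy \cite{LW,CP}, but the case $\gamma=1$ appears to have remained open.

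We settle this case, and we show that the solutions become as regular as Nishida's, locally, as soon as $t>0$. To our knowledge the second statement is new even for bounded data that stay away from the vacuum.

\section{Main result}

Write $m=\rho u$ and $U=(\rho,m)$, and consider the Cauchy problem for \eqref{euler} with
\begin{equation}\label{data}
U|_{t=0}=U_0=(\rho_0,\rho_0u_0).
\end{equation}
A \emph{convex entropy pair} is an entropy pair $(\eta,q)$ of class $C^2$ on $\{\rho>0\}$ with $\eta$ convex in $U$. The basic example is the energy $\eta_*=\rho u^2/2+\rho\ln\rho$. We put
\[
\EE(U):=\rho\,(1+u^2+\ln^+\rho),\qquad
\eta(U|\bar U):=\eta(U)-\eta(\bar U)-\nabla\eta(\bar U)\cdot(U-\bar U),
\]
so that $\eta_*(U|\bar U)=\rho(u-\bar u)^2/2+\rho\ln(\rho/\bar\rho)-\rho+\bar\rho$.

We assume that $\rho_0\not\equiv0$, that $\EE(U_0)\in L^1_{loc}(\RR)$, and that \emph{one} of the following conditions holds.

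\begin{itemize}
\item[(H1)] (Uniformly spread mass and energy.) There are $\ell,M>0$ such that every interval $I$ of length $\ell$ satisfies
\[
\int_I\rho_0\,dx\ge \ell/M,\qquad \int_I\EE(U_0)\,dx\le M\ell .
\]
\item[(H2)] (Finite relative energy.) There is a profile $\bar U(x)$, with $\ln\bar\rho$ Lipschitz and $\bar u$ bounded and Lipschitz, such that
\[
\int_\RR\Big(\eta_*(U_0|\bar U)+\bar\rho\,\big(\bar u_x^2+(\ln\bar\rho)_x^2\big)\Big)dx<\infty .
\]
\item[(H3)] (Uniformly local moments.) For some $\alpha>0$,
\[
\sup_{x}\int_x^{x+1}\big(\rho_0^{1+\alpha}+\rho_0e^{\alpha|u_0|}\big)dx'<\infty .
\]
\end{itemize}

Condition (H1) covers all periodic data with finite energy per period. Condition (H2) is the analogue of the class used in \cite{CP}, and it also permits vacuum at infinity: with $\bar u=0$ and $\bar\rho=1/(1+x^2)$, it holds whenever $\EE(U_0)+\rho_0\ln(1+|x|)$ is integrable. Condition (H3) contains \eqref{inv}, as well as \eqref{LSdata} for every $c_0$.

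\begin{theorem}\label{T1}
{\rm (Cauchy problem with locally finite energy.)}
Under these assumptions, problem \eqref{euler}, \eqref{data} has a weak solution
\[
U\in C([0,\infty);L^1_{loc}(\RR)),\qquad \EE(U)\in L^\infty_{loc}([0,\infty);L^1_{loc}(\RR)),
\]
with the following properties. Let $\Omega$ be the set of points $(t,x)$, $t>0$, such that $\rho(t,\cdot)$ has positive mass on each side of $x$.
\begin{itemize}
\item[(i)] The complement of $\Omega$ in $\{t>0\}$ consists of at most one half-line $\{t_-\}\times(-\infty,x_-]$ and at most one half-line $\{t_+\}\times[x_+,\infty)$. The first is absent if $\rho_0$ has infinite mass on $(-\infty,0)$ or vanishes near $-\infty$, and similarly for the second.
\item[(ii)] The functions $u$ and $\ln\rho$ are locally bounded in $\Omega$, and their variation in $x$ is locally bounded in $\Omega$, locally uniformly in $t$.
\item[(iii)] Every convex entropy pair satisfies $\del_t\eta(U)+\del_xq(U)\le0$ in $\Omega$.
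\item[(iv)] If \eqref{inv} holds with $K\ge0$, then $U$ takes its values in the set $\Sigma_K=\{|u|+\ln\rho\le K\}\cup\{0\}$. In that case
\[
\iint\big(\eta(U)\varphi_t+q(U)\varphi_x\big)dxdt+\int\eta(U_0)\varphi(0,\cdot)\,dx\ge0
\]
for all $0\le\varphi\in C_c^\infty([0,\infty)\times\RR)$ and all convex entropy pairs that are continuous on $\Sigma_K$.
\end{itemize}
\end{theorem}

Part (iv) recovers the existence statements of \cite{HW} and \cite[Theorem 2.2]{LS}. For the data \eqref{LSdata} with $c_0>1$ we obtain (i)--(iii), but we do not claim that the pointwise bounds propagate.

\begin{theorem}\label{T2}
{\rm (Uniform bounds and decay without smallness.)}
Under {\rm(H1)} the solution can be chosen so that, for all $t\ge\ell$ and all intervals $I$,
\begin{equation}\label{GL}
\|u(t)\|_{L^\infty}+\|\ln\rho(t)\|_{L^\infty}\le C,\qquad
\TV_I(u,\ln\rho)(t)\le C\Big(1+\frac{|I|}{t}\Big),
\end{equation}
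where $C$ depends only on $M$. If $|u_0|+|\ln\rho_0|\le K$, then \eqref{GL} holds for all $t>0$ with $C=C(K)$. If $U_0$ has period $L$, so does $U$, and the variation of $(u,\ln\rho)$ over a period is at most $CL/t$ for $t\ge\ell$.
\end{theorem}

Both results come from one local estimate. It concerns the \emph{tracking solutions} of Section 3, which are limits of front tracking approximations with piecewise constant data. Let $y$ be the mass coordinate, $X(t,y)$ the position of a particle, and $Y(t,y)$ the potential defined by $Y_y=u$, $Y_t=-\rho$.

\begin{theorem}\label{T3}
{\rm (Interior estimate.)}
Consider a tracking solution, and let $t_0\ge4\ell>0$. Suppose that $X$ and $Y$ have oscillation at most $D\ell$ on the square $|t-t_0|<4\ell$, $|y-y_0|<4\ell$. Then, on $J=(y_0-\ell,y_0+\ell)$,
\[
\|(u,\ln\rho)(t_0)\|_{L^\infty(J)}+\TV_J(u,\ln\rho)(t_0)\le C,
\]
where $C$ depends only on $D$.
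\end{theorem}

An exceptional half-line can occur in an entropy solution. Put
\[
a=\Big(1+\frac{x}{|t-1|}\Big)^+,\qquad \rho=e^{-a},\qquad u=a\,\sgn(t-1).
\]
This is a centered rarefaction wave preceded by its time reversal. It satisfies \eqref{inv}, it has all the properties in Theorem \ref{T1}, and $\rho(1,\cdot)=\mathbf 1_{x<0}$. Some condition at infinity is needed as well.

\begin{proposition}\label{P}
{\rm (Nonexistence.)}
Let $u_0=-x\ln x$ and $\rho_0=u_0^{-2}$ for $x>2$, and let $\rho_0=0$ elsewhere, so that $\EE(U_0)$ is bounded. For no $T>0$ is there a weak solution with $\rho(1+u^2)\in L^1_{loc}([0,T)\times\RR)$.
\end{proposition}

The proof of Theorem \ref{T3} has three new ingredients:
\begin{itemize}
\item a bound on the Riemann invariants, obtained from the displacement of a backward characteristic and from the energy flux across it;
\item a bound on the time integral of the variation of $\sqrt\rho$ which is \emph{sublinear} in Nishida's functional;
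\item a lower bound on the mean pressure felt by each particle, which prevents waves from staying near the vacuum.
\end{itemize}

Several of our tools are classical. The monotonicity of the variation of $\ln\rho$ goes back to Nishida \cite{Nishida}; see also Poupaud, Rascle, and Vila \cite{PRV}. For front tracking and simplified Riemann solvers we refer to Bressan \cite{Bressan}, for estimates along paths of fronts to Asakura \cite{A2}, and for backward characteristics to Dafermos \cite{Dafermos}. The weight $\sqrt\rho$ is the integrating factor of Lax \cite{Lax}. The convex potential of Section 6 expresses the positivity of the mass-momentum tensor; compare Serre \cite{Serre}.

The idea that the spreading of rarefaction waves controls the variation is due to Glimm and Lax \cite{GL}. They obtained estimates of the type \eqref{GL} for data of small oscillation; see also \cite{BCM}. For the isothermal system, large solutions with data of bounded variation, on the line or per period, are studied in \cite{A1,Frid}. Solutions in the class \eqref{inv} also arise in the limit $\gamma\to1$ \cite{CHW}. The closest finite-energy result is that of Schrecker and Schulz \cite{SS}, whose pressure is isothermal at high density but behaves like $\rho^\gamma$, $\gamma>1$, near the vacuum.

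Our regularity statements concern the solutions constructed here. We prove neither uniqueness nor convergence from the Navier--Stokes equations. For uniqueness with large data of bounded variation, or with small Sobolev data, see \cite{Cheng,CFK}.

The argument is organized as follows.

\smallskip
{\sl Step 1} (Section 3). We set up a front tracking method in which reflected waves are released only at discrete times. Shock fronts are then few compared with the inverse strength of a rarefaction front.

\smallskip
{\sl Step 2} (Section 4). We bound $|u|+\ln\rho$ from above in terms of $D$.

\smallskip
{\sl Step 3} (Section 5). We show that the local wave strength $F$ satisfies an inequality of the form $F(t)\le e^{C/\tau^2}(2+F(t-\tau))^{2/3}$. Iteration gives Theorem \ref{T3}.

\smallskip
{\sl Step 4} (Section 6). We approximate the data, bound the potentials, and pass to the limit.

\section{Front tracking method}

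\subsection{Mass coordinates and fronts}

Put
\[
v=1/\rho,\qquad R=\ln\rho,\qquad E=u^2/2+R,\qquad w=u+R,\qquad z=u-R .
\]
When $u$ and $R$ are bounded, system \eqref{euler} together with the energy inequality is equivalent \cite{Wagner} to
\begin{equation}\label{lag}
v_t-u_y=0,\qquad u_t+\rho_y=0,\qquad E_t+(\rho u)_y\le0 .
\end{equation}
The potentials are given by
\begin{equation}\label{pot}
dX=v\,dy+u\,dt,\qquad dY=u\,dy-\rho\,dt .
\end{equation}
The change of variables $x=X(t,y)$ is bi-Lipschitz, and in the variables $(t,x)$
\begin{equation}\label{potE}
dy=\rho\,dx-m\,dt,\qquad dY=m\,dx-\rho(1+u^2)\,dt .
\end{equation}
The symmetry $(y,u)\mapsto(-y,-u)$ exchanges $w$ with $-z$, and the two wave families with each other.

Let $g(\sigma)=2\sinh(\sigma/2)-\sigma$ for $\sigma\ge0$ and $g(\sigma)=0$ for $\sigma\le0$. This function is convex, and it is superadditive on $[0,\infty)$. Since $g'\le\sinh(\sigma/2)$ and $\sigma\le1+\sinh(\sigma/2)$ for $\sigma\ge0$, we have
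\begin{equation}\label{gprime}
g'\le1+g .
\end{equation}

Fix $h>0$ and put $\delta=2^{-1/h^2}$. Brackets denote the right value minus the left value. A \emph{$\pm$ front} with parameters $(s,\beta)$ is a moving jump with
\begin{equation}\label{front}
[R]=\pm s,\qquad [u]=s-\beta,\qquad \dot y=\pm\sqrt{\rho_l\rho_r}.
\end{equation}
Thus $[w]=2s-\beta$ and $[z]=-\beta$ across a $+$ front, while $[w]=-\beta$ and $[z]=2s-\beta$ across a $-$ front. We use two kinds of fronts:
\begin{itemize}
\item \emph{rarefaction fronts}, with strength $0<s\le\delta$ and $\beta=0$;
\item \emph{shock fronts}, with $\sigma:=-s\ge0$ and $\beta>0$.
\end{itemize}
The \emph{defect} of a shock front is $\kappa=\beta-g(\sigma)$. A shock front with $\kappa=0$ is an exact shock of \eqref{lag}.

The Riemann problem is solved by two waves whose strengths $s_\pm$ are the unique solution of
\[
s_+-s_-=[R],\qquad s_--g(-s_-)+s_+-g(-s_+)=[u].
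\]
Positive strengths are rarefactions and negative ones are shocks. The \emph{size} of a front is $f=|s_-|+|s_+|$, computed from the Riemann problem for its jump. A rarefaction front has $f=s$.

The jump of a shock front resolves into a reflected wave of strength $p$ and a wave of its own family of strength $p-\sigma$, where
\begin{equation}\label{refl}
\beta=g(\sigma-p)+g(-p)-2p .
\end{equation}
The right-hand side is decreasing in $p$, so $p<\sigma$ and the second wave is a shock. It follows that $f=\sigma+2b$, where $b=\max(-p,0)$ is the least nonnegative number with
\begin{equation}\label{G}
G(\sigma,b):=g(\sigma+b)+g(b)+2b\ge\beta .
\end{equation}
In particular $2b\le|\kappa|$.

\subsection{The scheme}

By \emph{step data} we mean bounded, piecewise constant $(R_0,u_0)$ whose intervals of constancy have lengths bounded below. We define a piecewise constant approximation $U^h$ by two rules.

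\begin{itemize}
\item[(R1)] Every jump at $t=0$, and every shock front at $t=h,2h,\dots$, is replaced by the solution of its Riemann problem. A rarefaction wave is cut into fronts of strength $\delta$ and at most one weaker front.
\item[(R2)] Two consecutive fronts at the same point interact, unless the left one is strictly slower. Fronts of opposite families exchange places and keep their parameters. Fronts of the same family merge, and their parameters are added.
\end{itemize}
When several fronts meet, (R2) is applied repeatedly, always to the leftmost possible pair. At the times $kh$ it is applied both before and after (R1). A \emph{step} is the evolution between two applications of (R1).

By \eqref{front}, two fronts of the same family merge only if $s_1+s_2\le0$. Hence either two shock fronts merge, or a shock front \emph{absorbs} a rarefaction front; in both cases the result is a shock front.

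We have $[w]\le0$ across $-$ fronts and $[z]\le0$ across $+$ fronts, and $w,z$ are monotone in a rarefaction wave. So every state created between outer states $U_l$ and $U_r$ satisfies
\begin{equation}\label{max}
w\le\max(w_l,w_r),\qquad z\ge\min(z_l,z_r).
\end{equation}
Therefore $\rho^h$ and all speeds are bounded. On a compact set we may thus assume that the data have finitely many jumps, and we do so. Each step then has finitely many interactions. Indeed, a merger lowers the number of fronts, and a crossing lowers the number of pairs in which a $+$ front lies to the left of a $-$ front.

Fix $T>0$. In Sections 3--5, $C_*$ denotes constants which may depend on the step data and on $T$, but not on $h$. The symbol $o(1)$ refers to $h\to0$ with the data fixed. Constants denoted by $C$ never depend on the step data.

Let $N$ be the total number of shocks and rarefaction waves issued by (R1) up to time $T$. The number of shock fronts at most doubles in each step, so $N\le C_*2^{T/h}$ and
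\begin{equation}\label{few}
N\delta=o(1).
\end{equation}
There are at most $N$ mergers of two shock fronts, and at most $N$ rarefaction fronts weaker than $\delta$.

\begin{lemma}\label{L-int}
{\rm (Interaction estimate.)}
The sum of the sizes is unchanged by {\rm(R1)} and by crossings. It does not increase when two shock fronts merge. It decreases by at least $s/(1+\beta)$ when a shock front with parameters $(-\sigma,\beta)$ absorbs a rarefaction front of strength $s$.
\end{lemma}

\begin{proof}
The first assertion follows from the definition of $f$. The second follows from \eqref{G}, because $G$ is superadditive on $[0,\infty)^2$.

In an absorption, $(\sigma,b)$ becomes $(\sigma-s,b+\theta)$ with $\theta\ge0$, and the loss of size is $2(s-\theta)$. We may assume $\theta>0$, so that $G(\sigma-s,b+\theta)=\beta$. Define $a>0$ by $g(a)=\beta-g(b)-2b$. Then $a\le\sigma+b$ by \eqref{G}. Convexity and \eqref{gprime} give
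\[
2\theta\le g(a)-g(\sigma-s+b+\theta)\le g'(a)(s-\theta)\le(1+\beta)(s-\theta).
\]
Hence $2(s-\theta)\ge4s/(3+\beta)\ge s/(1+\beta)$.
\end{proof}

\begin{lemma}\label{L-cons}
{\rm (Stability and consistency.)}
For $t\le T$, the supremum and the total variation of $(R^h,u^h)(t)$ are at most $C_*$. Moreover
\[
\int_0^T\sum_{\rm shock\ fronts}|\kappa|\,dt\le C_*h .
\]
\end{lemma}

\begin{proof}
Lemma \ref{L-int} gives $\sum f\le C_*$. Each front has $|[R]|\le f$ and $|[u]|\le f+g(f)$. This proves the first assertion, and it shows that $\beta\le C_*$.

Let $a_k$ be the total strength absorbed during the $k$-th step, and let $p_k$ be the total strength of the rarefactions issued at its end. Lemma \ref{L-int} gives $\sum a_k\le C_*$. Every rarefaction front is either absorbed or still present at the final time, so $\sum p_k\le C_*$ too.

In a step, the sums $\sum\kappa$ and $\sum\kappa^+$ start from zero. They do not increase when shock fronts merge, and they increase by at most $C_*s$ in an absorption. At the end of the step, \eqref{refl} gives $\kappa\ge-C_*p^+$ for each shock front. Throughout the step, therefore,
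\[
\sum\kappa^+\le C_*a_k,\qquad \sum\kappa\ge-C_*(a_k+p_k).
\]
So $\sum|\kappa|\le C_*(a_k+p_k)$, and we sum over the steps.
\end{proof}

A shock front contributes at most $C_*|\kappa|$ to each left-hand side in \eqref{lag}, apart from a nonpositive term in the third one. A rarefaction front contributes at most $C_*\delta s$. Hence $U^h$ satisfies \eqref{lag} up to measures of total mass $o(1)$. By Helly's theorem, a sequence $U^h$ converges in $C([0,T];L^1_{loc})$, for every $T$, to a solution of \eqref{lag}. We call the limit a \emph{tracking solution}, and from now on $h$ runs along this sequence. The limit $(R,u)$ is bounded on every strip $0\le t\le T$, has locally bounded variation, and is periodic if the data are.

We shall use two consequences. First, let $\Gamma$ be a polygonal graph $y=y(t)$ in a fixed compact set. Then, uniformly in $\Gamma$,
\begin{equation}\label{line}
\begin{split}
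\int_\Gamma(v^h\,dy+u^h\,dt)&=\int_\Gamma dX+o(1),\\
\int_\Gamma(u^h\,dy-\rho^h\,dt)&=\int_\Gamma dY+o(1).
\end{split}
\end{equation}
On a segment lying on a front, either adjacent state may be used. To prove this, put $X^h=X(t,y_0)+\int_{y_0}^yv^h\,dy'$, with $y_0$ to the left of all fronts. Then $X^h\to X$ locally uniformly, and $\int_0^T\sup_y|X^h_t-u^h|\,dt=o(1)$. The same argument applies to $Y$.

Second, Green's formula for the inequality $E^h_t+(\rho^hu^h)_y\le0$ holds on polygonal domains up to a uniform error $o(1)$, again with traces taken from either side.

Finally, tracking solutions satisfy all convex entropy inequalities for \eqref{euler}. By the chain rule for functions of bounded variation, only jumps need to be checked. A Rankine--Hugoniot jump with $[R]=\pm s$ produces energy at the rate $\sqrt{\rho_l\rho_r}\,(\sinh s-s)$, so \eqref{lag} forces $s=-\sigma<0$. Along a shock curve issuing from $U_l$, the Eulerian speed $\lambda=u_l\pm e^{\mp\sigma/2}$ decreases with $\sigma$, and
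\[
\frac{d}{d\sigma}\big([q]-\lambda[\eta]\big)=\lambda'(\sigma)\,\eta(U_l|U_r)\le0 .
\]

\section{Upper bounds for the Riemann invariants}

\subsection{Backward characteristics}

\begin{lemma}\label{L-char}
{\rm (Displacement and energy flux.)}
Suppose that $w^h=a$ in a region adjacent to a point $P$ of $\{t>0\}$. There is an increasing polygonal graph joining the line $t=0$ to $P$ such that every subarc $\Gamma$, with increments $\tau$ in $t$ and $\Delta$ in $y$, satisfies
\begin{align}
\int_\Gamma dX&\ge\tau\Big(a-\ln\frac\Delta\tau\Big)+o(1),\label{c1}\\
\int_\Gamma\big(E^h\,dy-\rho^hu^h\,dt\big)&\ge\Delta\,\max\Big(a-2,\ \ln\frac\Delta\tau-\frac12\Big)+o(1).\label{c2}
\end{align}
The errors are uniform for $P$ in a compact set.
\end{lemma}

\begin{proof}
List from left to right the states which arrive at $P$ from earlier times. By \eqref{max}, the largest value of $w$ among them is at least $a$. Take the leftmost state with this value.

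If it is not the first state of the list, then $[w]>0$ across the front on its left. This front is a $+$ rarefaction front. We follow it backward, using the state on its right.

If it is the first state, then the front on its right, if there is one, has $[w]\le0$. It is a $-$ front or a $+$ shock front, so its speed is at most the density $\rho$ of the chosen state. We follow backward the line $\dot y=\rho$.

We repeat this choice whenever the curve meets a front or an interaction point. The process is finite. Indeed, the curve crosses each segment of a $-$ front at most once, it follows each segment of a $+$ rarefaction front that it meets down to the lower end, and it cannot run transversally into a $+$ shock front.

Along the curve, $w\ge a$ and $e^{-\delta}\rho\le\dot y\le\rho$. Hence $v\dot y+u\ge a-\delta-\ln\dot y$, and \eqref{c1} follows from \eqref{line} and Jensen's inequality. Moreover $E\dot y-\rho u=(E-u)\dot y+O(C_*\delta)$, and
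\[
E-u=\frac{u^2}2-2u+w\ge a-2,\qquad E-u\ge R-\frac12\ge\ln\dot y-\frac12 .
\]
With Jensen's inequality this gives \eqref{c2}.
\end{proof}

Draw such a curve from $(t,y_1)$, and its symmetric counterpart from $(t,y_2)$, where $y_1<y_2$. Let $\Delta_+$ and $\Delta_-$ be the masses they cross during $[t-\tau,t]$. The energy inequality between the two curves gives
\begin{equation}\label{cone}
\int_{y_1}^{y_2}E^h(t)\,dy+\sum_\pm\Delta_\pm\Big(\ln\frac{\Delta_\pm}{\tau}-\frac12\Big)
\le\int_{y_1-\Delta_+}^{y_2+\Delta_-}E^h(t-\tau)\,dy+o(1).
\end{equation}
This will be used in Section 6.

\subsection{An interior bound}

The properties established so far are preserved by translations and dilations of $(t,y)$. To prove Theorem \ref{T3} we may therefore assume that
\begin{equation}\label{norm}
|X|,\,|Y|\le D\quad\text{in }Q_4,\qquad\text{where } Q_r:=\{|t|<r,\ |y|<r\},
\end{equation}
the initial time being at most $-4$. Until the end of Section 5, $C$ depends only on $D$.

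\begin{proposition}\label{P-K}
{\rm (Upper bound.)}
There is $K=K(D)\ge0$ such that $|u^h|+R^h\le K$ in $Q_2$ for all small $h$.
\end{proposition}

\begin{proof}
By \eqref{pot} and \eqref{norm}, $\iint_{Q_4}(v+\rho)\le C$. We have $1+u^2=X_tY_y-X_yY_t$. For a cutoff $\theta$ supported in $Q_4$ and equal to $1$ on $Q_3$, this gives
\[
\iint\theta^2(1+u^2)=-\iint X\big((\theta^2)_t\,u+(\theta^2)_y\,\rho\big)\le C+C\iint\theta|u| .
\]
Since $|R|\le v+\rho$, we obtain $\iint_{Q_3}|E|\le C$. Define
\[
B(r)=1+\iint_{Q_r}\big(|E|+\rho|u|\big),\qquad
K(r)=\limsup_{h\to0}\ \sup_{Q_r}\big(|u^h|+R^h\big).
\]
We claim that, for $1\le r<r+3d\le3$,
\begin{equation}\label{KB}
K(r+d)\le Cd^{-2}B(r+3d).
\end{equation}

By symmetry it suffices to bound a value $a$ of $w^h$ in $Q_{r+d}$. Follow the curve of Lemma \ref{L-char} backward until $\max(\tau,\Delta)=d$. The resulting arc $\Gamma$ lies in $Q_{r+2d}$. If $\tau=d$, then \eqref{c1} gives $ad\le2D+o(1)$.

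If $\Delta=d$, extend $\Gamma$ by two half-lines $t=\text{const}$ to a graph over the $y$-axis. Test the energy inequality below this graph with a cutoff which equals $1$ on $Q_{r+2d}$ and is supported in $Q_{r+3d}$. On the half-lines $E^h\ge-v^h$, so together they contribute at least $-4D+o(1)$. By \eqref{c2},
\[
(a-2)d\le Cd^{-1}B(r+3d)+4D+o(1).
\]
This proves \eqref{KB}.

Next, test the energy inequality in \eqref{lag} with $\theta\,(D-Y)\ge0$, where the cutoff $\theta$ now equals $1$ on $Q_r$ and is supported in $Q_{r+d}$. We find
\[
\iint\theta\rho\Big(\frac{u^2}2-R\Big)\le Cd^{-1}B(r+d).
\]
Since $R\le K(r+d)$ on the support of $\theta$, \eqref{KB} yields $\iint_{Q_r}\rho u^2\le Cd^{-2}B(r+3d)$. By the Cauchy--Schwarz inequality,
\[
B(r)\le Cd^{-1}B(r+3d)^{1/2}.
\]
With $r_k=3-2^{-k}$ this reads $\ln B(r_k)\le C(1+k)+\frac12\ln B(r_{k+1})$. As $B(3)$ is finite, iteration gives $B(5/2)\le C$. Finally, \eqref{KB} with $r=7/4$ and $d=1/4$ bounds $K(2)$.
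\end{proof}

\section{Estimate of the total variation}

Put $c=e^K$ and $\tau_0=1/(5c)$. In $Q_2$ all fronts have speed at most $c$ in absolute value. For $0\le a\le\tau_0$, let $F^h(a)$ be the total size of the fronts lying in $|y|\le1+4ca$ at time $-a$, after any interactions at that time.

Fix $0\le a<a'\le\tau_0$ and set
\[
\tau=a'-a,\qquad L=1+4ca,\qquad A=2+F^h(a'),
\]
\[
\QQ=(-a',-a]\times\{|y|\le L+3c\tau\}.
\]
All fronts in $\QQ$ descend from fronts counted in $F^h(a')$. By Lemma \ref{L-int},
\begin{equation}\label{budget}
\sum_{\text{fronts in }\QQ\text{ at time }t}f\le A,\qquad
\sum_{\text{absorptions in }\QQ}\frac{s}{1+\beta}\le A .
\end{equation}
Let $\zeta(y)$ be equal to $1$ for $|y|\le L+c\tau$, equal to $0$ for $|y|\ge L+2c\tau$, and affine in between.

\subsection{Spreading of rarefaction fronts}

Strong shocks are almost perfect reflectors, which is why the loss in Lemma \ref{L-int} degenerates as $\beta\to\infty$. However, Proposition \ref{P-K} confines them to regions of small density. This leads to a weighted estimate.

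\begin{lemma}\label{L-spread}
{\rm (Sublinear estimate.)}
Summing over all fronts, we have
\[
\int_{-a'}^{-a}\sum\zeta\,f\,|\dot y|^{1/2}\,dt\le CA^{2/3}+o(1).
\]
\end{lemma}

\begin{proof}
By symmetry we consider only the $+$ fronts $y_1(t)<y_2(t)<\cdots$. Let $\alpha_j=[\sqrt\rho]$ at $y_j$. We call $(y_j,y_{j+1})$ a \emph{gap} and give it the width
\[
\omega_j=\int_{y_j}^{y_{j+1}}\sqrt{v^h}\,dy,
\]
with $\omega_j=\infty$ for the last front. By \eqref{front},
\begin{equation}\label{sq}
[\sqrt\rho]-\dot y\,[\sqrt v]=
\begin{cases}0&\text{on a $-$ front},\\ 2\alpha_j&\text{on the $+$ front }y_j.\end{cases}
\end{equation}
On a $+$ front we also have $\dot y\sqrt{v_l}=\sqrt{\rho_r}$ and $\dot y\sqrt{v_r}=\sqrt{\rho_l}$. Hence, whatever $-$ fronts the gap contains,
\begin{equation}\label{width}
\dot\omega_j=\alpha_j+\alpha_{j+1}.
\end{equation}

Put $\eps=\delta A^{-1/2}$, call a gap \emph{short} if $\omega_j<\eps$, and define
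\[
\WW(t)=\sum_j\zeta(y_j)\min(\omega_j,\eps).
\]
By \eqref{norm} we have $\int_{-2}^2\sqrt{v^h}\,dy\le C$, so that
\begin{equation}\label{room}
\sum_{|y_j|<2}\min(\omega_j,\eps)\le C .
\end{equation}
The function $\WW$ is continuous under (R2), since only gaps of zero width disappear. Under (R1) it loses at most $N\eps$ in total. Since $|\zeta'\dot y_j|\le1/\tau$, it follows from \eqref{room} and \eqref{few} that
\begin{equation}\label{W}
\int_{-a'}^{-a}\sum_{\text{short gaps}}\zeta(y_j)\,\dot\omega_j\,dt\le C+o(1).
\end{equation}

Call a shock front \emph{strong} if $\beta>4\ln A$, and \emph{weak} otherwise. A gap is bounded by
\begin{itemize}
\item[(a)] two rarefaction fronts, or
\item[(b)] a rarefaction front and a weak shock front, or
\item[(c)] a rarefaction front and a strong shock front, or
\item[(d)] two shock fronts.
\end{itemize}
Within a step, a gap persists until its two ends merge, and its type can only move down this list. We bound from below the contribution of each type to \eqref{W}.

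\smallskip
{\sl Type} (a). By \eqref{room}, all but at most $N+C/\eps$ of the rarefaction fronts in the support of $\zeta$ are left ends of short gaps of this type. Each such front has $0<\alpha_j\le C\delta$. By \eqref{width}, the contribution is at least
\[
\int_{-a'}^{-a}\sum_{\text{rarefactions}}\zeta(y_j)\,\alpha_j\,dt-CA^{1/2}+o(1).
\]

\smallskip
{\sl Type} (c). A $+$ shock front in $Q_2$ satisfies
\[
\beta=z_l-z_r=w_l-z_r-2R_l\le2K-2R_l .
\]
If it is strong, then $\sqrt{\rho_l}\le C/A$, and so $|\alpha_j|\le Cf/A$. A short gap has length at most $C\delta$, so for small $h$ it lies in $\QQ$ whenever $\zeta(y_j)\ne0$. Each front bounds at most two gaps. By \eqref{budget}, the contribution is at least $-C$.

\smallskip
{\sl Types} (b) {\sl and} (d). Consider one gap in one step, and the time interval during which it has one of these types. Integrating by parts, its contribution is
\[
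\int\zeta(y_j)\,\frac d{dt}\min(\omega_j,\eps)\,dt\ge-2\eps .
\]
It remains to count the gaps that contribute. For each of them, one of three things happens:
\begin{itemize}
\item it is bounded by a shock front at the end of the step, or at time $-a$;
\item it is closed by, or adjacent to, a merger of two shock fronts;
\item it is closed by an absorption at a weak shock front, which takes place in $\QQ$.
\end{itemize}
Over all steps, the first two cases concern at most $CN$ gaps. All but $N$ rarefaction fronts have strength $\delta$. So, by \eqref{budget}, the third case concerns at most $N+(1+4\ln A)A/\delta$ gaps. The total contribution is thus at least $-CA^{1/2}\ln A+o(1)$.

\smallskip
Inserting these bounds in \eqref{W}, we get
\[
\int_{-a'}^{-a}\sum_{\text{rarefactions}}\zeta(y_j)\,\alpha_j\,dt\le CA^{2/3}+o(1).
\]
On the other hand, \eqref{sq} gives
\[
2\int_{-a'}^{-a}\sum_j\zeta(y_j)\,\alpha_j\,dt
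=\int\zeta\sqrt{v^h}\,dy\,\Big|_{t=-a'}^{t=-a}-\iint\zeta'\sqrt{\rho^h}\,dydt,
\]
and the right-hand side is bounded by $C$ in absolute value. Since $\alpha_j\le0$ on shock fronts, we conclude that $\int\sum_j\zeta(y_j)|\alpha_j|\,dt\le CA^{2/3}+o(1)$.

Finally, $|\alpha_j|=2|\dot y_j|^{1/2}\sinh(|s|/4)\ge|s|\,|\dot y_j|^{1/2}/2$. We have $f=s$ for a rarefaction front and $f\le|s|+|\kappa|$ for a shock front, and the defects contribute $o(1)$ by Lemma \ref{L-cons}.
\end{proof}

\subsection{Fronts cannot stay near the vacuum}

The weight $|\dot y|^{1/2}$ degenerates at the vacuum. The next two lemmas remove it. The first one does not use the normalization \eqref{norm}.

\begin{lemma}\label{L-press}
{\rm (Mean pressure on a particle.)}
Suppose that a tracking solution satisfies $|X|\le D$ on $[t_1,t_1+\tau]\times I$, where $I$ is an interval. Then, for every $y\in I$,
\[
Y(t_1,y)-Y(t_1+\tau,y)\ge\frac{\tau|I|}{8D}\exp\Big(-\frac{C_0D^2}{\tau^2}\Big),
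\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Choose $\theta\in C_c^\infty(t_1,t_1+\tau)$ with $0\le\theta\le1$, $\int\theta\ge\tau/2$, and $\int|\theta''|\le C_0/(8\tau)$. The left-hand side is at least
\[
P(y):=\int\theta'\,Y\,dt=\int\theta\rho\,dt .
\]
We have $P'=\int\theta'u\,dt=-\int\theta''X\,dt$, so $|P'|\le C_0D/(8\tau)$. The Cauchy--Schwarz inequality gives $P\int\theta v\,dt\ge\tau^2/4$. Since $\int_Iv\,dy\le2D$, it follows that
\[
\int_I\frac{dy}{P}\le\frac{8D}\tau .
\]
Therefore $\sup_IP\ge\tau|I|/(8D)$ and $\int_I|(\ln P)'|\,dy\le C_0D^2/\tau^2$.
\end{proof}

\begin{lemma}\label{L-path}
{\rm (Weight of a path.)}
For small $h$, every polygonal graph $\Gamma$ which consists of fronts and crosses $\QQ$ from $t=-a'$ to $t=-a$ satisfies
\[
S:=\int_\Gamma|\dot y|^{1/2}\,dt\ge e^{-C/\tau^2}.
\]
\end{lemma}

\begin{proof}
On each segment use the adjacent state of lower density. Then $\rho\le|\dot y|\le\sqrt{c\rho}$ and $|u|\le K-\ln\rho$, so
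\[
|u\dot y-\rho|\le|\dot y|^{1/2}(c\rho)^{1/4}(1+K-\ln\rho)\le C|\dot y|^{1/2}.
\]
By \eqref{line}, $Y$ changes by at most $CS+o(1)$ along $\Gamma$. The coordinate $y$ changes by at most $CS$. In $Q_2$ we have $u^2\le C(1+v)$, and hence $|Y(t,y)-Y(t,y')|\le C|y-y'|^{1/2}$. If $\Gamma$ starts at $(-a',\bar y)$, it follows that
\[
Y(-a',\bar y)-Y(-a,\bar y)\le C(S+S^{1/2})+o(1).
\]
By Lemma \ref{L-press} with $I=[-2,2]$, the left-hand side is at least $e^{-C/\tau^2}$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Consider the region $|y|\le L+c(-a-t)$, $-a'\le t\le-a$. No front enters through its sides, and $\zeta=1$ on it. To a front in this region at time $t$, attach the minimum $\psi$ of $\int_{-a'}^t|\dot y|^{1/2}dt'$ over all its lines of ancestors.

The sum $\sum f\psi$ over the region vanishes at $t=-a'$. By Lemma \ref{L-int} it does not increase under (R1) or (R2). Between interactions it grows at a rate at most $\sum\zeta f|\dot y|^{1/2}$. Lemmas \ref{L-spread} and \ref{L-path} therefore give
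\[
e^{-C/\tau^2}F^h(a)\le C\big(2+F^h(a')\big)^{2/3}+o(1).
\]
Thus $\Lambda(a):=\ln\big(2+\limsup_{h\to0}F^h(a)\big)$ satisfies
\[
\Lambda(a)\le\frac{C}{(a'-a)^2}+\frac23\,\Lambda(a'),\qquad 0\le a<a'\le\tau_0 .
\]
Moreover $\Lambda\le C_*$ by Lemma \ref{L-int}. Iterating along $a_k=\tau_0(1-1/k)$, we obtain
\[
\Lambda(0)\le C\sum_{k\ge1}(2/3)^kk^4\le C .
\]
The dependence on the step data has disappeared.

Since $|[R]|\le f$ and $|[u]|\le f+g(f)$, the variation of $(u,R)(0,\cdot)$ on $(-1,1)$ is at most $C$. Together with $\int_{-1}^1v\,dy\le2D$, this gives $R\ge-C$ there. Finally $|u|+R\le K$ by Proposition \ref{P-K}. Theorem \ref{T3} is proved. \qed

\section{Convergence and compactness of solutions}

\subsection{Approximation and energy bounds}

Let $\mathcal A_n$ denote averaging over the cells of a uniform mesh whose size tends to zero, and let $0<\eps_n\le1/2$ tend to zero. Put
\[
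U_{0,n}=(1-\eps_n)\,\mathcal A_nU_0+\eps_n(1,0).
\]
By Jensen's inequality and Lebesgue's differentiation theorem,
\begin{equation}\label{init}
U_{0,n}\to U_0,\qquad \eta_*(U_{0,n})\to\eta_*(U_0)\qquad\text{in }L^1_{loc}(\RR).
\end{equation}
Under (H1) or (H3) these are step data, since $\EE(U_0)$ is uniformly locally integrable. For periodic data we let the mesh size divide the period. Data satisfying \eqref{inv} are treated under (H3), and then $U_{0,n}$ lies in the convex set $\Sigma_K$.

Under (H2), let $\bar U_n$ be equal to $\bar U$ on $[-n,n]$ and to $\bar U(\pm n)$ for $\pm x>n$. We redefine $U_{0,n}=\bar U_n$ for $|x|>n$. We take $\eps_n$ and the mesh so small that $\int\eta_*(U_{0,n}|\bar U_n)\,dx$ stays bounded.

Let $U_n$ be a tracking solution with the data $U_{0,n}$. From now on, $C$ is independent of $n$.

\begin{lemma}\label{L-en}
{\rm (Energy estimates.)}
For all $T,L>0$,
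\begin{equation}\label{E}
\sup_n\ \sup_{t\le T}\int_{-L}^L\EE(U_n(t))\,dx<\infty .
\end{equation}
More precisely, the following bounds hold for large $n$ and $t\le T$.
\begin{itemize}
\item Under {\rm(H1)}, if $T\ge\ell$, then $\int_x^{x+T}\EE(U_n)\,dx'\le CT$ for all $x$, and $X_n,Y_n$ have oscillation at most $CT$ on each square $[0,T]\times[y,y+T]$. Here $C=C(M)$.
\item Under {\rm(H2)}, $\int_\RR\eta_*(U_n|\bar U_n)\,dx\le C(T)$.
\item Under {\rm(H3)}, $\int_x^{x+1}\big(\EE(U_n)+\rho_nu_n^4\big)dx'\le C(T)$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $n$.

\smallskip
{\sl Case} (H1). By scaling, assume $\ell=1$. Initially, every mass interval $I$ satisfies $\int_I(v+|E|)\,dy\le C(1+|I|)$. Apply \eqref{cone} with $\tau=t$. Since $\sup_{\Delta>0}\Delta(C-\ln(\Delta/t))=te^{C-1}$, we obtain
\[
\int_IE(t)\,dy\le C(1+|I|+t).
\]
Let $V(t)=\sup_{|I|=T}\int_Iv(t)\,dy$, which is bounded on $[0,T]$. Note that $u^2/2+R^+\le E+v$. Testing $v_t=u_y$ with a cutoff of slope $1/T$ gives
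\[
V(t)\le CT+\frac CT\int_0^t\big(T+V(t')\big)dt' .
\]
Hence $\int_I(v+u^2+R^+)\,dy\le CT$ whenever $|I|=T$ and $t\le T$.

This bounds the oscillation of $X(t,\cdot)$ on $I$, and the time derivative of its mean over $I$. The estimate for $X$ follows. In particular, particles move by at most $CT$, so an $x$-interval of length $T$ carries mass at most $CT$. This gives the estimate for $\EE$, and then \eqref{potE} gives the one for $Y$.

\smallskip
{\sl Case} (H2). Put $\bar R=\ln\bar\rho$. Since $U=\bar U$ for large $|x|$, the energy inequality and \eqref{euler} give
\[
\frac d{dt}\int\eta_*(U|\bar U)\,dx\le-\int\Big(\rho(u-\bar u)(u\bar u_x+\bar R_x)+(\rho-\bar\rho)(\bar u_x+\bar u\bar R_x)\Big)dx .
\]
We have $\rho(u-\bar u)^2/2+(\sqrt\rho-\sqrt{\bar\rho})^2\le\eta_*(U|\bar U)$. So the right-hand side is at most
\[
C\int\eta_*(U|\bar U)\,dx+C\int\bar\rho\,(\bar u_x^2+\bar R_x^2)\,dx,
\]
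and Gronwall's lemma applies.

\smallskip
{\sl Case} (H3). For $0<\xi<1$ and $k=1/(1-\xi^2)$, the functions $\rho^ke^{\pm k\xi u}$ are convex entropies with fluxes $(u\pm\xi)\rho^ke^{\pm k\xi u}$; see \cite{HW}. Hence $\eta_\xi=\rho^k\cosh(k\xi u)$ is a convex entropy, and $|q_\xi|\le(1+|u|)\eta_\xi$. By (H3) and the Cauchy--Schwarz inequality, $\eta_{\xi_0}(U_0)$ is uniformly locally integrable for some $\xi_0\le1/3$.

Let $\xi_0/2\le\xi\le\xi_0$. We compute
\[
\del_\xi\eta_\xi=k^2\eta_\xi\big(2\xi R+(1+\xi^2)\,u\tanh(k\xi u)\big).
\]
If $R\ge-2\xi|u|$, this is at least $(|u|/2-C)\eta_\xi$. Otherwise $\rho<1$, $\eta_\xi\le\rho^{k/2}$, and $|u|\le C|R|$, so $q_\xi$ and $\del_\xi\eta_\xi$ are bounded. In both cases,
\[
|q_\xi|\le2\,\del_\xi\eta_\xi+C(1+\eta_\xi).
\]
Take $\mu=\xi_0/(4T)$ and $\xi(t)=\xi_0-2\mu t$. The entropy inequalities yield, for every $x_0$,
\[
\frac d{dt}\int e^{-\mu|x-x_0|}\,\eta_{\xi(t)}\,dx\le C\int e^{-\mu|x-x_0|}\,(1+\eta_{\xi(t)})\,dx .
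\]
Since $\EE+\rho u^4\le C(1+\eta_\xi)$, Gronwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\

\noindent{\bf Step 1: the potentials.}
Regard $y_n$ and $Y_n$ as functions of $(t,x)$ vanishing at the origin. By \eqref{potE} and \eqref{E}, their $x$-derivatives are locally equi-integrable, uniformly for $t\le T$, and their $t$-derivatives are bounded in $L^\infty(0,T;L^1_{loc})$. So they are equicontinuous. Along a subsequence, $y_n\to y$ and $Y_n\to Y$ locally uniformly on $[0,\infty)\times\RR$.

Put $U=(y_x,Y_x)$. Then $U_n(t)\rightharpoonup U(t)$ weakly in $L^1_{loc}$ for every $t$. Also $U(0)=U_0$, and $U$ inherits the bound \eqref{E} by convexity.

By \eqref{potE}, $(-Y_n,y_n)$ is the $(t,x)$-gradient of a function whose Hessian is
\begin{equation}\label{hess}
\begin{pmatrix}\rho_n(1+u_n^2)&-\rho_nu_n\\-\rho_nu_n&\rho_n\end{pmatrix}\ge0 .
\end{equation}
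Hence there is a convex $C^1$ function $\Phi$ with $\Phi_t=-Y$ and $\Phi_x=y$. As $\Phi$ lies above its tangent planes, the limits
\[
y_\pm=\lim_{x\to\pm\infty}y(t,x)=\lim_{x\to\pm\infty}\Phi(t,x)/x
\]
do not depend on $t$. They may be infinite, and $y_-<y_+$. The set $\Omega$ is the open set $\{t>0,\ y_-<y<y_+\}$.

\medskip\noindent{\bf Step 2: regularity in $\Omega$.}
Let $I\subset(y_-,y_+)$ be a compact interval and let $T>0$. By monotonicity and compactness, there is $L$ such that $y(t,-L)<\min I$ and $y(t,L)>\max I$ for all $t\le T$. For large $n$, therefore, $|X_n|\le L$ and $|Y_n|\le C$ on the rectangle $[0,T]\times I$ in mass coordinates.

By Theorem \ref{T3}, the functions $u_n$, $\ln\rho_n$ and their variations in $x$ are bounded near each point of $\Omega$, uniformly in $n$ and $t$. By Helly's theorem, for every $t>0$ they converge in $L^1_{loc}$ on the section of $\Omega$ at time $t$. This proves (ii) and (iii).

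\medskip\noindent{\bf Step 3: the vacuum set.}
Suppose that $y_->-\infty$, which excludes (H1). Fix $T$, and put $\Pi(x)=Y(0,x)-Y(T,x)\ge0$. This is the limit of $\int_0^T\rho_n(1+u_n^2)\,dt$.

Under (H2) we have $\rho_n(1+u_n^2)\le C\rho_n+C\eta_*(U_n|\bar U_n)$, so $\Pi$ is integrable near $-\infty$. Under (H3), the Cauchy--Schwarz inequality gives
\[
\int_x^{x+1}\Pi\,dx'\le C\int_0^T\big(y(t,x+1)-y_-\big)^{1/2}dt\to0\qquad\text{as }x\to-\infty .
\]
In both cases $\Pi(x_k)\to0$ for some sequence $x_k\to-\infty$.

We claim that the set $\{y=y_-\}$ meets at most one time level $t\ge0$. Otherwise there are $0\le t_1<t_2=T$ and $\bar x$ such that $y(t_i,x)=y_-$ for $x\le\bar x$ and $i=1,2$. The convex function $\Psi=\Phi-y_-x$ is nondecreasing in $x$, and it is constant on each of these two half-lines. Let $l(t)$ be the affine function that interpolates the two constants.

By convexity, $\Psi\le l$ on $[t_1,t_2]\times(-\infty,\bar x]$. The oscillation of $\Psi_t(\cdot,x_k)$ is at most $\Pi(x_k)$, so $\Psi(t,x_k)\to l(t)$. Monotonicity in $x$ now gives $\Psi=l$ on this half-strip. Thus $y=y_-$ and $Y$ is constant there.

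Fix $y'\in(y_-,y_+)$ and let $\eps>0$ be small. For large $n$ we have $\bar x\le X_n\le L$ on $[t_1,t_2]\times[y_-+\eps,y']$, with $L$ independent of $\eps$. By Lemma \ref{L-press}, $Y_n$ decreases along the path of the particle $y_-+\eps$ by at least some $c_1>0$ independent of $\eps$ and $n$.

The mass between this path and the line $x=\bar x$ tends to $\eps$. By \eqref{E}, the momentum between them is at most $C\sqrt\eps$ in the limit. Since $Y$ is constant on $x=\bar x$, we find $c_1\le C\sqrt\eps$. This is false for small $\eps$, and the claim follows.

If $\rho_0$ vanishes near $-\infty$, the exceptional level is $t=0$. If $\rho_0$ has infinite mass on $(-\infty,0)$, there is none. The same holds for $y_+$, and (i) is proved.

\medskip\noindent{\bf Step 4: the equations.}
For all but at most three values of $t$, the functions $U_n(t)$ and $\rho_nu_n^2(t)$ converge in $L^1_{loc}(\RR)$. By \eqref{E} and dominated convergence, they converge in $L^1_{loc}([0,\infty)\times\RR)$. With \eqref{init}, this shows that $U$ is a weak solution of \eqref{euler}, \eqref{data}.

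If \eqref{inv} holds, then \eqref{max} keeps $U_n$ in the compact set $\Sigma_K$. Part (iv) follows by bounded convergence.

\medskip\noindent{\bf Step 5: continuity in time.}
Let $I=[y_1,y_2]\subset(y_-,y_+)$, where $y(0,\cdot)$ takes each of the values $y_1,y_2$ only once. This excludes countably many values. Let $\chi_t$ be the indicator function of $\{x:\,y(t,x)\in I\}$.

On bounded sets, $(1-\chi_t)\rho(t)$ has uniformly small mass when $I$ is large. By \eqref{E}, the same holds for $(1-\chi_t)|m(t)|$. So it suffices to show that $\chi_tU(t)$ is continuous in $L^1$. It is weakly continuous by Step 1, and therefore strongly continuous for $t>0$ by Step 2.

To treat $t=0$, let $I_d=[y_1-d,y_2+d]\subset(y_-,y_+)$. By Step 2 and \eqref{E}, $\int_{I_d}|E_n(t)|\,dy\le C$ for $t\le1$ and large $n$. Apply \eqref{cone} to the approximations of $U_n$. If $\max\Delta_\pm=d$ for some $\tau\le t$, then $d\,(\ln(d/t)-1/2)\le C$, which is impossible for small $t$. So for small $t$ we may take $\tau=t$ with $\Delta_\pm<d$, and we obtain
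\[
\int_IE_n(t)\,dy\le\int_IE_n(0)\,dy+\int_{I_d\setminus I}|E_n(0)|\,dy+2t .
\]
Recall that $E\,dy=\eta_*\,dx$ at fixed time. Letting $n\to\infty$, then $t\to0$, then $d\to0$, and using \eqref{init}, we get
\[
\limsup_{t\to0}\int\eta_*(\chi_tU(t))\,dx\le\int\eta_*(\chi_0U_0)\,dx .
\]
By weak lower semicontinuity, the integrals converge. Now we use a theorem of Visintin \cite{Visintin}: on a bounded set, weak $L^1$ convergence becomes strong if the integrals of a strictly convex, lower semicontinuous function converge to the finite integral for the limit. Hence $\chi_tU(t)\to\chi_0U_0$ in $L^1$. Theorem \ref{T1} is proved. \qed

\subsection{Proof of Theorem \ref{T2}}

Let $t\ge\ell$. Apply the first case of Lemma \ref{L-en} with $T=2t$, and then Theorem \ref{T3} on the squares $(0,2t)\times(y_0-t,y_0+t)$, $y_0\in\RR$. We find that $|u_n(t)|+|\ln\rho_n(t)|\le C(M)$, and that the variation of these functions on every open mass interval of length $t/2$ is at most $C(M)$. Mass and length are then comparable, so \eqref{GL} holds for $U_n$, and hence for $U$.

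If $|u_0|+|\ln\rho_0|\le K$, then (H1) holds for every $\ell>0$ with $M=M(K)$, and the sequence $U_n$ does not depend on $\ell$. So \eqref{GL} holds for all $t>0$.

If $U_0$ has period $L$, so do $U_n$ and $U$. Apply \eqref{GL} to an interval of $k$ periods, divide by $k$, and let $k\to\infty$. \qed

\subsection{Proof of Proposition \ref{P}}

Suppose that such a solution exists. Define $\Phi_0$ and $Y_0$ by $\Phi_0''=\rho_0$, $Y_0'=\rho_0u_0$, and $\Phi_0(0)=\Phi_0'(0)=Y_0(0)=0$. Put
\[
\Phi(t,x)=\Phi_0(x)-tY_0(x)+\int_0^t(t-t')\,\rho(1+u^2)(t',x)\,dt' .
\]
By \eqref{euler}, the distributional Hessian of $\Phi$ has the form \eqref{hess}. So $\Phi$ is a finite convex function on $(0,T)\times\RR$.

As $t'\to0$, we have $\Phi(t',\cdot)\to\Phi_0$ and $\Phi_t(t',\cdot)\to-Y_0$ in $L^1_{loc}$. By convexity, also $\Phi_x(t',\cdot)\to\Phi_0'$. Compare $\Phi(t,0)$ with the tangent plane at $(t',x)$ and let $t'\to0$. For $0<t<T$ and almost every $x>2$, this gives
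\[
\Phi(t,0)\ge\Phi_0(x)-x\Phi_0'(x)-tY_0(x)
=\int_2^x\Big(\frac{t}{r\ln r}-\frac1{r\ln^2r}\Big)dr .
\]
The right-hand side tends to $+\infty$ with $x$, a contradiction. \qed

\end{document}
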